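\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}

\title{Maximum Flows, Exchange Networks, and Almost-Linear Time\\ Intersection of Graphic Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that flow problems can still be solved in almost-linear time when the sources and sinks in use must form spanning trees of given graphs. The basic example is graphic matroid intersection: given two graphs on the same $m$ edges, find a largest or heaviest set of edges that is a forest in both.

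We reduce the unweighted problem to $O(\log^2 m)$ maximum flow computations on networks with $O(m\log m)$ arcs. We solve the weighted problem, for polynomially bounded integer weights, by a recursion on minimum-cost flows. Both algorithms are exact and deterministic, and both run in time $m^{1+o(1)}$. For graphs with $n$ vertices, the best earlier bounds that we know are $\Ot(m+n^{3/2})$ without weights (Blikstad, Mukhopadhyay, Nanongkai and Tu, STOC 2023) and $\Ot(m\sqrt n)$ with weights (Gabow and Xu, FOCS 1989). We also obtain almost-linear time algorithms for minimum-weight colorful spanning trees and, for fixed $k$, for minimum-weight unions of $k$ disjoint spanning trees or arborescences.
\end{abstract}

\section{Introduction}

Matroid intersection is one of the central generalizations of bipartite matching and network flow \cite{Edm70,Sch03}. In its graphic case we are given two graphs whose edges are indexed by the same $m$ elements, and we seek a largest or heaviest set that is a forest in both. This case contains bipartite matching and several constrained spanning tree problems. It also decides whether a linear electrical network with controlled sources is solvable for generic values of its parameters \cite{Rec89}. On graphs with $n$ vertices and $O(n)$ edges, the best running time that we know is the $\Ot(n^{3/2})$ bound\footnote{The notation $\Ot$ hides polylogarithmic factors. We charge unit time for arithmetic on words long enough to hold an index or an input number.} that Gabow and Xu \cite{GX89} obtained in 1989.

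Maximum flow was long held at the same exponent. Christiano, Kelner, M\k{a}dry, Spielman and Teng \cite{CKMST11} lowered it for approximate flows in undirected graphs, and asked for algorithms that handle directed graphs and run in nearly-linear time. The work that followed led to almost-linear time algorithms for maximum and minimum-cost flow \cite{CKL22,BCK23}. These algorithms work with one constraint per vertex or arc. They do not apply directly to spanning trees, whose polytope can have exponentially many facets.

In this paper we extend the almost-linear bound to flows that are constrained by spanning trees. We work with a model, called a tree network, that contains both maximum flow and graphic matroid intersection. We solve the unweighted problem with $O(\log^2m)$ maximum flow computations and $O(m\log^5m)$ further time (Theorem~\ref{thm:card}). We solve the weighted problem in time $m^{1+o(1)}$ (Theorem~\ref{thm:weighted}).

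The idea is easy to describe. The classical algorithms improve a spanning tree by exchanging one of its edges for another. It is tempting to let a maximum flow choose many exchanges at once, but exchanges that are legal separately may be illegal together. We therefore keep $O(\log n)$ copies of the current tree and give each copy its own small network. Every integral flow in one of these networks is a legal set of simultaneous exchanges. Together the networks have enough capacity to express the change from the current tree to \emph{any} other tree. One flow computation thus produces $O(\log n)$ trees whose average closes an $\Omega(1/\log n)$ fraction of the distance to the optimum.

It remains to turn this average back into a single tree. Without weights we do so by repeated halving, much as one rounds a half-integral flow along Euler tours. With weights we cut the improvement into short pieces, and optimize recursively over the few edges in the best piece.

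Our results have limits. They concern graphic matroids and matroids built from them by networks, and they say nothing about general matroids. The weighted algorithm assumes polynomially bounded integer weights, and it allows only unit capacities on arcs. A problem about $k$ trees in one graph costs us a factor of $k$.

\subsection{Previous Work on Flows and Matroid Intersection}

Edmonds \cite{Edm70} proved the min-max theorem for matroid intersection. Frank \cite{Fra81} gave the weight-splitting algorithm for the weighted problem. Tree networks are a special case of the submodular flows of Edmonds and Giles \cite{EG77}.

For graphic matroids, Gabow and Stallmann \cite{GS85} gave specialized algorithms. Gabow and Xu \cite{GX89} reached time $\Ot(m\sqrt n)$, with or without polynomially bounded weights. Blikstad, Mukhopadhyay, Nanongkai and Tu \cite{BMNT23} improved the unweighted bound to $\Ot(m+n^{3/2})$.

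The closest work that we know is by Arkhipov and Kolmogorov \cite{AK24}. They use maximum flows to find $k$ forests of largest union in a single graph. For fixed $k$ this takes almost-linear time and improves on Gabow and Westermann \cite{GW92}. That problem is an unweighted special case of ours. For the other classical extension of bipartite matching, maximum-cardinality matching in general graphs, a recent preprint gives an almost-linear time algorithm \cite{OAI26}. We do not use it.

Several of our ingredients have ancestors. Graphic matroids have been replaced by simpler ones at a bounded loss, for example in \cite{BSY21}. Gabow \cite{Gab95} used centroid decompositions in submodular flow algorithms. Our halving procedure combines Euler partitions \cite{Gab76} with the merging of bases in swap rounding \cite{CVZ10}. The scaling of prices in Section~\ref{sec:weighted} is in the style of discrete convex analysis \cite{Mur03}, and its last step is the classical primal-dual one \cite{Fra81}. Trading a reduction in size for a proportional number of recursive calls is a pattern familiar from \cite{CKL22}.

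\subsection{Outline}

Section~\ref{sec:prelim} defines tree networks and states the tools that we need. Section~\ref{sec:simple} introduces exchange networks and solves the unweighted problem. Section~\ref{sec:weighted} solves the weighted problem, and Section~\ref{sec:apps} derives the applications.

\section{Spanning Trees, Tree Networks, and Flow Solvers}\label{sec:prelim}

\subsection{Graph Theory Definitions}

Graphs may have parallel edges but have no loops. For a graph $H=(V,E)$ and $S\subseteq E$, let $r(S)$ be the size of a largest forest in $S$. For a spanning tree $T$, put
\[
\gap_T(S)=r(S)-|T\cap S|\ge0 .
\]
An \emph{exchange} for $T$ is a pair $(e,t)$ with $e\notin T$ and $t\in T$ such that $T+e-t$ is a spanning tree. We \emph{glue} several connected graphs by identifying one vertex from each. A spanning tree of the result is a union of spanning trees of the parts. We write $x_+=\max(x,0)$ and $x_-=\max(-x,0)$, and $f(Z)$ for the sum of a function $f$ over a set $Z$.

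\subsection{Tree Networks and Their Cuts}

\begin{definition}[Tree networks]
A \emph{tree network} consists of a directed graph $(N,A)$ with integer capacities $u\ge0$, integer supplies $b:N\to\mathbb Z$, two connected undirected graphs $H^+$ and $H^-$ with edge sets $E^+$ and $E^-$, and a map $\pi:E^+\cup E^-\to N$. Its size is $m=|N|+|A|+|E^+|+|E^-|$.
\end{definition}

We call the members of $N$ nodes, to distinguish them from the vertices of $H^\pm$. For $Z\subseteq N$, let $E^\pm(Z)$ be the set of edges $e\in E^\pm$ with $\pi(e)\in Z$. A chosen edge $e$ of $H^+$ delivers one unit to the node $\pi(e)$. A chosen edge of $H^-$ removes one.

\begin{definition}[Configurations]
A \emph{configuration of order $k$} consists of spanning trees $T^+_1,\dots,T^+_k$ of $H^+$, spanning trees $T^-_1,\dots,T^-_k$ of $H^-$, and an integral $\varphi:A\to\mathbb Z$ with $0\le\varphi\le ku$. The \emph{excess} of a node $v$ is
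\[
\ex(v)=k\,b(v)+\sum_{j}|T_j^+\cap E^+(v)|-\sum_j|T_j^-\cap E^-(v)|+\varphi(\text{arcs into }v)-\varphi(\text{arcs out of }v).
\]
The \emph{surplus} is $\Delta=\sum_v\ex(v)_+$. The order is $1$ unless we say otherwise.
\end{definition}

The \emph{unweighted problem} is to find a configuration of least surplus $\Delta^*$. If $H^+$ and $H^-$ have no edges, this is the maximum flow problem. If $A$ is empty, $b=0$, and each node carries one edge of each graph, it is graphic matroid intersection.

The \emph{value} of a cut $Z\subseteq N$ is
\[
\lambda(Z)=b(Z)+r(E^+)-r\big(E^+(N\setminus Z)\big)-r\big(E^-(Z)\big)-u(\text{arcs out of }Z).
\]
For a configuration $(T^+,T^-,\varphi)$, let $\res(Z)$ be the sum of $u-\varphi$ over the arcs out of $Z$ plus the sum of $\varphi$ over the arcs into $Z$. Summing the excesses over $Z$ gives
\begin{equation}\label{eq:cut}
\ex(Z)-\lambda(Z)=\res(Z)+\gap_{T^+}\big(E^+(N\setminus Z)\big)+\gap_{T^-}\big(E^-(Z)\big).
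\end{equation}
The right side is nonnegative and $\ex(Z)\le\Delta$. Hence $\lambda(Z)\le\Delta^*$ for every $Z$.

\subsection{Computing Flows and Exchanges}

We use the following theorem of van den Brand et al.\ \cite{BCK23} as a black box.

\begin{theorem}[Fast flows]\label{thm:flow}
Consider a directed graph with $m$ arcs, integer supplies and capacities of magnitude at most $U$, and integer costs of magnitude at most $C$, where $U,C\ge2$. An integral minimum-cost flow, and hence a maximum flow, can be computed deterministically in time $m^{1+o(1)}\log U\log C$.
\end{theorem}

The same solver gives shortest paths with negative lengths, and optimal integral node potentials for minimum-cost flows. We also need a fast form of the symmetric exchange property. Appendix~\ref{sec:appendix} contains these standard arguments.

\begin{lemma}[Symmetric exchanges]\label{lem:swap}
Let $T$ and $T'$ be spanning trees of a graph with $n$ vertices. For every $e\in T\setminus T'$ there is an $f\in T'\setminus T$ such that $T-e+f$ and $T'+e-f$ are both spanning trees. After $O(n\log n)$ preprocessing, we can find $f$ and make either change in amortized time $O(\log^2n)$.
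\end{lemma}

\section{A Simple Algorithm for the Unweighted Problem}\label{sec:simple}

Suppose that $T$ is a path with $k$ edges and that $k$ further edges join its two ends. Each of these may be exchanged with each edge of $T$, so the bipartite graph of exchanges has a matching of size $k$. Yet only one exchange can be made at a time. We need a network that knows about such conflicts.

\subsection{From Exchange Networks to Optimal Configurations}

\begin{definition}[Exchange networks]\label{def:net}
Let $T$ be a spanning tree of $H=(V,E)$. An \emph{exchange network of width $K$} for $T$ is an acyclic directed graph with unit capacities and one \emph{terminal} for each edge of $H$. No arc enters a terminal of $E\setminus T$, leaves a terminal of $T$, or joins two terminals. The other nodes fall into $K$ classes, and no arc joins different classes. A \emph{flow} $\psi$ must be conserved at the non-terminals, and $\chi_\psi(e)$ denotes its net outflow at the terminal $e$. We require:
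\begin{enumerate}
\item[(i)] if $\psi$ is an integral flow through a single class, then $\one_T+\chi_\psi$ is the indicator vector of a spanning tree;
\item[(ii)] for every $S\subseteq E$, there are at least $\gap_T(S)$ arc-disjoint paths from $S$ to $E\setminus S$.
\end{enumerate}
\end{definition}

Our algorithm rests on two facts, which we prove in Sections~\ref{sec:construct} and~\ref{sec:halving}.

\begin{theorem}[Logarithmic width]\label{thm:net}
Every spanning tree has an exchange network of width $O(\log|V|)$ with $O(|E|\log|V|)$ arcs, at most two of which leave any terminal. It can be built in time $O(|E|\log|V|)$.
\end{theorem}

\begin{lemma}[Halving]\label{lem:halve}
Given a configuration of order $2k$ and surplus $\Delta$, we can find one of order $k$ and surplus at most $\Delta/2$ in time $O(km\log^2m)$.
\end{lemma}

Given trees $T^+$ and $T^-$, form a network $X=X(T^+,T^-)$ as follows. Take an exchange network for $T^-$ and the \emph{reverse} of an exchange network for $T^+$, and identify each terminal $e$ with the node $\pi(e)$. By adding empty classes, we assume that both widths equal the same power of two $K=O(\log m)$. A flow $\psi$ in $X$ is a flow in each of the two networks, and we read $\chi_\psi$ in their original orientations. Let $\delta_\psi(v)$ be its net inflow at $v\in N$.

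\begin{lemma}\label{lem:X}
The network $X$ has the following properties.
\begin{enumerate}
\item[a.] Let $\psi$ be an integral flow, and let $(T_j^+,T_j^-)$ be the trees given by its part in class $j$. These $K$ pairs contribute to the excess $K$ times what $(T^+,T^-)$ contributes, plus $\delta_\psi$.
\item[b.] For $Z\subseteq N$, there are at least $\gap_{T^+}(E^+(N\setminus Z))+\gap_{T^-}(E^-(Z))$ arc-disjoint paths from $Z$ to $N\setminus Z$.
\item[c.] For any spanning trees $\widehat T^+,\widehat T^-$ there is a flow $\psi$ with $\chi_\psi=\one_{\widehat T^\pm}-\one_{T^\pm}$ on $E^\pm$. Replacing $T^\pm$ by $\widehat T^\pm$ changes the excess by $\delta_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e\in E^-$, a change of $\chi_\psi(e)$ in the multiplicity of $e$ changes the excess of $\pi(e)$ by $-\chi_\psi(e)$. This is the net inflow at that terminal. For $e\in E^+$ both signs are reversed. Part a now follows from (i), and part b from (ii).

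For part c, any spanning tree $\widehat T$ satisfies $|\widehat T\cap S|-|T\cap S|\le\gap_T(S)$ for all $S$. By (ii), this is at most the capacity of any cut that separates $S$ from the other terminals. The max-flow min-cut theorem therefore provides a flow with net outflows $\one_{\widehat T}-\one_T$.
\end{proof}

The algorithm appears in Figure~\ref{fig:card}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
Choose any trees $T^+,T^-$. With one maximum flow, choose the $\varphi$ that minimizes the surplus for these trees. Then repeat the following round.
\begin{enumerate}
\item To $X(T^+,T^-)$ add the residual arcs of $\varphi$, an arc of capacity $\ex(v)_+$ from a new source to each $v\in N$, and an arc of capacity $\ex(v)_-$ from each $v\in N$ to a new sink.
\item Compute an integral maximum flow, of value $\nu$. Let $Z$ be the set of nodes of $N$ on the source side of a minimum cut. If $\nu=0$, return the configuration and $Z$.
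\item Form a configuration of order $K$. Its trees come from Lemma~\ref{lem:X}a. Its flow is $K\varphi$, augmented by the flow on the residual arcs.
\item Apply Lemma~\ref{lem:halve} $\log_2K$ times to obtain the new $(T^+,T^-,\varphi)$.
\end{enumerate}
\end{minipage}}
\caption{The algorithm for the unweighted problem}\label{fig:card}
\end{figure}

\begin{theorem}[Unweighted tree networks]\label{thm:card}
The algorithm in Figure~\ref{fig:card} returns a configuration and a cut $Z$ with $\Delta=\lambda(Z)=\Delta^*$. It computes $O(\log^2m)$ maximum flows in networks with $O(m\log m)$ arcs and takes $O(m\log^5m)$ further time. If capacities and supplies have magnitude at most $U\ge2$, the total time is $m^{1+o(1)}\log U$.
\end{theorem}

\begin{proof}
Consider a round that starts with surplus $\Delta$. The arcs at the source and the sink contribute
\[
\sum_{v\notin Z}\ex(v)_++\sum_{v\in Z}\ex(v)_-=\Delta-\ex(Z)
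\]
to the minimum cut. By Lemma~\ref{lem:X}b and \eqref{eq:cut}, the other arcs contribute at least $\ex(Z)-\lambda(Z)$. So
\[
\nu\ge\Delta-\lambda(Z)\ge\Delta-\Delta^*.
\]
In particular, $\nu=0$ implies $\Delta=\lambda(Z)=\Delta^*$.

The flow in step 3 lies between $(K-1)\varphi$ and $(K-1)\varphi+u$, so it is allowed at order $K$. By Lemma~\ref{lem:X}a and conservation, the new excess of $v$ is $K\ex(v)$, minus the flow from the source to $v$, plus the flow from $v$ to the sink. No excess crosses zero, so the new surplus is $K\Delta-\nu$. After step 4 it is at most $\Delta-\nu/K$. Each round therefore multiplies $\Delta-\Delta^*$ by at most $1-1/K$, and $\Delta=\Delta^*$ forces $\nu=0$.

At the start $\Delta-\Delta^*\le m$. Indeed, putting our initial trees into an optimal configuration raises its surplus by at most $|T^+|+|T^-|$. Since surpluses are integers, there are $O(K\log m)$ rounds. Apart from its maximum flow, each takes time $O(Km\log^2m)$.
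\end{proof}

\subsection{Constructing an Exchange Network of Logarithmic Width}\label{sec:construct}

We prove Theorem~\ref{thm:net}. First we divide $T$ into nested subtrees called \emph{regions}, starting with $T$ itself at depth $0$. Each region $R$ is the union of two subtrees $R_0$ and $R_1$, its \emph{sides}, which share a single vertex $z$, its \emph{center}.

If $R$ has one edge, let $z$ be one of its ends, $R_0=R$ and $R_1=\{z\}$, and divide no further. Otherwise let $z$ be a centroid of $R$. Group the branches at $z$ so that each side has at most two thirds of the edges, and make the two sides regions of the next depth. There are $O(\log|V|)$ depths, and regions of equal depth share no edge.

Assign each $e\notin T$ to the deepest region $R$ that contains both of its ends. We may then name these ends $e_0\in R_0$ and $e_1\in R_1$.

The network has one class for each depth $i$ and each $\sigma\in\{0,1\}$. For every region $R$ of depth $i$, root the side $R_\sigma$ at the center $z$. For each vertex $v\ne z$ of $R_\sigma$, let $p(v)$ be its parent and $t(v)$ the edge to its parent. We create two new nodes $v^{\rm in}$ and $v^{\rm out}$, which belong to this side only, and the arcs
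\[
v^{\rm in}\to v^{\rm out},\qquad v^{\rm out}\to t(v),\qquad v^{\rm out}\to p(v)^{\rm in}\quad\text{if }p(v)\neq z .
\]
For each edge $e$ assigned to $R$ with $e_\sigma\ne z$, we add the arc $e\to(e_\sigma)^{\rm in}$. The bounds on width, size and time are immediate. We check the two conditions of Definition~\ref{def:net}.

\paragraph{Proof of (i).}
An integral flow through the class $(i,\sigma)$ is a union of paths. Each starts at an edge $e$ assigned to some region $R$. It climbs a segment $e_\sigma=v_0,v_1,\dots,v_l$ of $R_\sigma-z$, and ends at $t(v_l)$. The segments in one region are vertex-disjoint, because of the arcs $v^{\rm in}\to v^{\rm out}$. Different paths have different first terminals and different last terminals. So adding the former to $T$ and removing the latter gives a set $T'$ with $|T'|=|T|$.

We claim that, in each region $R$ of depth $i$, every vertex is connected to $z$ in $T'$. No edge of $R_{1-\sigma}$ was removed, so this holds on that side. A vertex on a segment is joined to $v_0$ by the surviving edges $t(v_0),\dots,t(v_{l-1})$, and $v_0$ is joined to $R_{1-\sigma}$ by $e$. Any other vertex $v\neq z$ of $R_\sigma$ keeps the edge $t(v)$, and the claim follows by induction on its distance from $z$.

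The ends of every removed edge thus remain connected. Hence $T'$ is connected, and it is a spanning tree.

\paragraph{Proof of (ii).}
Let $F=T\cap S$. For each region $R$ and each $\sigma$, consider the components into which the edges of $F\cap R_\sigma$ divide the vertices of $R_\sigma$. \emph{Mark} a component if it avoids the center and contains $e_\sigma$ for some $e\in S\setminus T$ assigned to $R$. Let $\mu$ be the total number of marked components.

Each marked component gives a path that starts at such an $e$, climbs to the top vertex $v$ of the component, and ends at $t(v)$. The edge $t(v)$ is in $T\setminus F$, so it is not in $S$. These $\mu$ paths have no non-terminal in common, so they are arc-disjoint.

Now add to $F$ one auxiliary edge from each marked component to the center of its region. In the resulting graph, both ends of each $e\in S\setminus T$ are connected to the center of the region of $e$. So $|F|+\mu$ edges connect the ends of every edge of $S$. This gives $r(S)\le|F|+\mu$, that is, $\mu\ge\gap_T(S)$.\qed

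\subsection{The Proof of Lemma~\ref{lem:halve}}\label{sec:halving}

Group the $2k$ trees of each graph into $k$ pairs. We will make the two trees of each pair equal and make $\varphi$ even, without increasing the surplus. Keeping one tree from each pair and halving $\varphi$ then halves every excess.

A pair of trees has a \emph{loose end} at $\pi(e)$ for each edge $e$ that lies in exactly one of them. An arc with odd flow has a loose end at each of its two nodes. The excess of a node always has the same parity as its number of loose ends. If $v$ has a loose end, we can \emph{push} from $v$ in one of three ways.
\begin{itemize}
\item For an arc with odd flow, raise the flow by $1$ if the arc leaves $v$, and lower it by $1$ otherwise. The flow stays between $0$ and $2ku$.
\item For $e\in T\setminus T'$, where $\{T,T'\}$ is a pair in $H^+$, replace $T$ by the tree $T-e+f$ of Lemma~\ref{lem:swap}.
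\item For $e\in T\setminus T'$, where $\{T,T'\}$ is a pair in $H^-$, replace $T'$ by $T'+e-f$.
\end{itemize}
In each case one unit of excess moves from $v$ to some node $w$, possibly $v$ itself. Two loose ends disappear and none is created. We have no control over $w$, and we need none.

A \emph{walk} from $v$ pushes from $v$, and then keeps pushing from the node that received the last unit as long as that node has odd excess. Such a node has a loose end, so the walk is well defined. Its net effect is to move one unit from its first node to its last. If $\ex(v)$ is odd, the walk stops at a different node of odd excess, and both become even. If all excesses are even, it can stop only at $v$, and no excess changes.

We start walks in three stages.
\begin{enumerate}
\item We start from nodes of odd positive excess, while there are any. Each walk lowers the surplus by $1$ at its first node and raises it by at most $1$ at its last.
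\item We start from the remaining nodes of odd excess. These are all negative, so the surplus does not change.
\item We start from any node that still has a loose end. No excess changes.
\end{enumerate}
At the end there are no loose ends, as required. There were $O(km)$ of them, and each push takes amortized time $O(\log^2m)$.\qed

\section{An $m^{1+o(1)}$ Algorithm for the Weighted Problem}\label{sec:weighted}

The walks of Section~\ref{sec:halving} may increase the cost of a configuration, so weights require another idea. We will make only a small part of the improvement that a flow suggests, and round that part by a recursive call.

\subsection{Costs and Prices}

A \emph{weighted instance} is a tree network with $A=\emptyset$, together with integer costs $c$ on $E^+\cup E^-$ and integer bounds $\alpha\le\beta$ on $N$. Put $\rho_v(x)=\max(\alpha_vx,\beta_vx)$. The \emph{objective} of a configuration of order $k$ is
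\[
P=\sum_{j=1}^k\big(c(T_j^+)+c(T_j^-)\big)+\sum_v\rho_v(\ex(v)).
\]
We want a configuration of order $1$ that minimizes $P$. Large values of $\beta_v$ and $-\alpha_v$ enforce $\ex(v)=0$. An arc $(v,w)$ of unit capacity can be simulated in this model. We glue to $H^+$ two parallel edges, one mapped to $v$ at cost $0$ and one mapped to $w$ at the cost of the arc, and we lower $b(v)$ by $1$.

For \emph{prices} $y\in\mathbb R^N$, let $c_y(e)=c(e)\pm y(\pi(e))$ for $e\in E^\pm$, and define the concave function
\[
g(y)=\min_{T^+,T^-}\big(c(T^+)+c(T^-)+y\cdot\ex\big)=b\cdot y+\min_{T^+}c_y(T^+)+\min_{T^-}c_y(T^-).
\]
Since $\rho_v(x)\ge y_vx$ whenever $\alpha_v\le y_v\le\beta_v$, every configuration of order $k$ satisfies
\begin{equation}\label{eq:weak}
P\ge k\,g(y)\qquad\text{for all }y\in[\alpha,\beta].
\end{equation}

\begin{theorem}[Weighted tree networks]\label{thm:weighted}
Consider a weighted instance of size $m$ whose numbers are integers of magnitude $m^{O(1)}$. In deterministic time $m^{1+o(1)}$ we can find a configuration and integral prices $y\in[\alpha,\beta]$ with $P=g(y)$. By \eqref{eq:weak}, both are optimal.
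\end{theorem}

Let $m_0$ be the size of the original instance. Throughout the recursion we fix
\[
L=\log_2(2m_0)\qquad\text{and}\qquad q=2^{\,5+\lceil\sqrt L\,\rceil}.
\]
Recursive calls keep the costs, narrow the bounds, and change each supply by at most $m_0$ in total. All numbers therefore have $O(L)$ bits.

\subsection{The Algorithm and Its Analysis}

The algorithm has two stages. The first improves the prices within smaller and smaller boxes, using the following lemma.

\begin{lemma}[Box steps]\label{lem:box}
Let $h\ge1$, and let $Q\subseteq[\alpha,\beta]$ be a box with integer corners and sides of length at most $2h$. We can find an integral $y\in Q$ with
\[
g(y)\ge\max_Qg-8qh
\]
in $O(qL^2)$ iterations. Each iteration solves one minimum-cost flow problem with $O(m\log m)$ arcs and takes $O(m\log m)$ further time. If $m>q/2$, it may also solve one weighted instance of size at most $16m/q$ in the sense of Theorem~\ref{thm:weighted}.
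\end{lemma}

The second stage looks for a configuration that matches the prices. For integral $y\in[\alpha,\beta]$, we define the \emph{tight network} of $y$, which is an unweighted tree network.

Its graphs are $H^\pm_y$, whose spanning trees are exactly the minimum spanning trees of $H^\pm$ under $c_y$. To build them, take for each value $\theta$ the edges of cost $\theta$, with all cheaper edges contracted. Discard loops and glue all the components. This takes one run of Kruskal's algorithm.

Its nodes are those of $N$ and a \emph{hub} $o$. The supply of $o$ is $r(E^-)-r(E^+)-b(N)$, so the excesses always sum to zero. There is an arc $v\to o$ if $y_v=\beta_v$, and an arc $o\to v$ if $y_v=\alpha_v$. These arcs have capacity $2\sum_{v\in N}|b(v)|+2m+1$, so that $\lambda(Z)<0$ whenever one of them leaves $Z$.

Let $\Delta(y)$ be the least surplus in the tight network. Let
\[
G_h(y)=\max\big\{g(y')-g(y):\ y'\in[\alpha,\beta],\ \|y'-y\|_\infty\le h\big\}
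\]
be the gain that is available within distance $h$ of $y$.

\begin{lemma}[Tight networks]\label{lem:tight}
Let $y\in[\alpha,\beta]$ be integral.
\begin{enumerate}
\item[a.] The trees of any configuration of surplus $0$ in the tight network satisfy $P=g(y)$.
\item[b.] $\Delta(y)\le G_1(y)$.
\item[c.] Given an optimal configuration of the tight network with $\Delta(y)>0$, one shortest path computation on $O(m\log m)$ arcs yields an integral $y'\in[\alpha,\beta]$ with $\Delta(y')<\Delta(y)$.
\end{enumerate}
\end{lemma}

We postpone the proofs of both lemmas. The algorithm appears in Figure~\ref{fig:weighted}.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{enumerate}
\item Set $y=\alpha$. Let $h_0$ be the least power of two that is at least $\max(1,\|\beta-\alpha\|_\infty)$.
\item For $h=h_0,h_0/2,\dots,1$, replace $y$ by the result of Lemma~\ref{lem:box} on the box $\{y'\in[\alpha,\beta]:\|y'-y\|_\infty\le h\}$.
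\item Solve the tight network of $y$ by Theorem~\ref{thm:card}. If its surplus is $0$, return its trees and $y$. Otherwise update $y$ by Lemma~\ref{lem:tight}c and repeat this step.
\end{enumerate}
\end{minipage}}
\caption{The algorithm for the weighted problem}\label{fig:weighted}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Correctness follows from Lemma~\ref{lem:tight}, by induction on the size. For the running time, we first bound the number of repetitions of step 3.

Suppose the box step at scale $h$ moves $y$ to $y'$. Every point within distance $h$ of $y'$ is within distance $2h$ of $y$, so
\[
G_h(y')\le G_{2h}(y)-G_h(y)+8qh .
\]
For $h=h_0$ the first two terms cancel. In general, concavity gives $G_h(y)\ge G_{2h}(y)/2$, and hence
\[
\frac{G_h(y')}{h}\le\frac{G_{2h}(y)}{2h}+8q .
\]
After step 2 we therefore have $G_1(y)\le8q(1+\log_2h_0)=O(qL)$. By Lemma~\ref{lem:tight}, step 3 runs $O(qL)$ times.

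A call of size $m$ thus spends time $qm\cdot m_0^{o(1)}$ outside the recursion. It makes $O(qL^3)$ recursive calls of size at most $16m/q$, and it makes none if $m\le q/2$. The total size of the calls grows by a factor of $O(L^3)$ from one depth to the next, and the depth is $O(\sqrt L)$. The total time is
\[
q\cdot m_0^{1+o(1)}\cdot 2^{O(\sqrt L\log L)}=m_0^{1+o(1)}.\qedhere
\]
\end{proof}

\subsection{The Proof of Lemma~\ref{lem:box}}

In this proof $\alpha$ and $\beta$ denote the corners of $Q$, and $\rho$ and $P$ are defined by them. Thus $\beta_v-\alpha_v\le2h$. We start with any trees $(T^+,T^-)$. Each iteration either stops or lowers their objective $P$.

\paragraph{The flow problem.}
In $X(T^+,T^-)$, give cost $c(e)$ to each arc at the terminal of a non-tree edge $e$, and cost $-c(t)$ to each arc at the terminal of a tree edge $t$. Other arcs cost nothing. Then $\cost(\psi)=\sum_ec(e)\chi_\psi(e)$. We minimize
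\[
\Psi(\psi)=\cost(\psi)+\sum_v\big[\rho_v(\ex(v)+\delta_\psi(v))-\rho_v(\ex(v))\big]
\]
over flows $\psi$ in $X$.

Up to a constant, this is a minimum-cost flow problem. Give each node $v$ the supply $\ex(v)$, and add a hub $o$ with supply $-\ex(N)$. Add uncapacitated arcs $v\to o$ of cost $\beta_v$ and $o\to v$ of cost $-\alpha_v$. We compute an integral optimum $\psi$, write $\Psi(\psi)=-\Gamma\le0$, and compute optimal integral potentials $y$ with $y_o=0$.

The arcs at the hub force $y\in Q$. By linear programming duality, relaxing conservation on $N\cup\{o\}$ with the multipliers $y$ does not change the optimum. That is, every flow $\psi'$ in $X$ satisfies
\[
\cost(\psi')+y\cdot(\ex+\delta_{\psi'})\ge\sum_v\rho_v(\ex(v))-\Gamma .
\]
Add $c(T^+)+c(T^-)$ to both sides, and take for $\psi'$ the flows of Lemma~\ref{lem:X}c. We obtain
\begin{equation}\label{eq:dual}
g(y)\ge P-\Gamma .
\end{equation}
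By \eqref{eq:weak}, $P\ge\max_Qg$. So if $\Gamma<8qh$, we may return $y$. Assume from now on that $\Gamma\ge8qh$.

\paragraph{Cutting the flow into blocks.}
Decompose $\psi$ into paths between terminals. There are at most $2m$ of them, by Theorem~\ref{thm:net}. Regard each path as a single arc between two nodes of $N$. Any set $J$ of these arcs is an integral flow in $X$, so $\delta_J$ and $\Psi(J)$ are defined.

Partition the arcs into closed trails and open trails, so that exactly $\delta_\psi(v)_-$ open trails start at $v$ and exactly $\delta_\psi(v)_+$ end there. List the trails one after another. Cut the list into $q$ consecutive blocks $J_1,\dots,J_q$, each with at most $\ell=\lceil2m/q\rceil$ arcs. We claim that
\begin{equation}\label{eq:blocks}
\sum_{i=1}^q\Psi(J_i)\le-\Gamma+4qh .
\end{equation}

The costs of the blocks add up to $\cost(\psi)$, so only the terms with $\rho$ need attention. Let $\delta_i(v)$ be the number of open trails that end at $v$ with an arc of $J_i$, minus the number that start at $v$ with an arc of $J_i$. These numbers sum to $\delta_\psi(v)$, and each is zero or has the sign of $\delta_\psi(v)$. The function $x\mapsto\rho_v(\ex(v)+x)-\rho_v(\ex(v))$ is convex and vanishes at $0$. Hence the sum of its values at the $\delta_i(v)$ is at most its value at $\delta_\psi(v)$.

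The vectors $\delta_{J_i}$ differ from the $\delta_i$ by pairs of corrections. Each pair adds $1$ at some node $v$ in one block, and subtracts $1$ at $v$ in another. There is one pair for each cut inside a trail, and one more at the first node of each closed trail that is cut. This makes at most $2q$ pairs. Adding $1$ to the argument of $\rho_v$ raises it by at most $\beta_v$, and subtracting $1$ raises it by at most $-\alpha_v$. Each pair therefore costs at most $2h$, which proves \eqref{eq:blocks}.

Since $\Gamma\ge8qh$, the best block $J$ has $\Psi(J)\le-\Gamma/(2q)$.

\paragraph{The recursive call.}
If $m\le q/2$, then $\ell=1$ and $J$ is a single exchange. We make it, and $P$ changes by $\Psi(J)$.

Otherwise, apply Lemma~\ref{lem:X}a to $J$. This gives a configuration of order $K$ with excess $K\ex+\delta_J$. Each $\rho_v$ is subadditive and positively homogeneous, so
\[
\rho_v\big(K\ex(v)+\delta_J(v)\big)\le(K-1)\rho_v(\ex(v))+\rho_v\big(\ex(v)+\delta_J(v)\big).
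\]
Its objective is therefore at most $KP+\Psi(J)$.

Let $W$ be the set of edges that are terminals of paths in $J$, so that $|W|\le2\ell$. All the trees of this configuration agree with $T^\pm$ outside $W$. Form a smaller instance by contracting the tree edges outside $W$, deleting the non-tree edges outside $W$, and keeping only the nodes $\pi(W)$. The contributions of the contracted edges are added to the supplies. No loops arise, since every non-tree edge of $W$ forms an exchange with a tree edge of $W$. The new instance has size at most $4\ell\le16m/q$.

Its configurations of order $k$ are the configurations of our instance whose trees agree with $T^\pm$ outside $W$. The two objectives differ by $k$ times a constant. We solve the new instance recursively. The result has objective equal to the value of some prices, so by \eqref{eq:weak} its objective is at most $1/K$ times that of any configuration of order $K$. Restoring the contracted edges, we obtain trees with objective at most
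\[
P+\frac{\Psi(J)}K\le P-\frac{\Gamma}{2qK}.
\]

\paragraph{The number of iterations.}
By \eqref{eq:dual}, $\Gamma\ge P-\max_Qg$. So each iteration that does not stop multiplies the nonnegative quantity $P-\max_Qg$ by at most $1-1/(2qK)$. It also lowers the integer $P$ by at least $1$. This quantity starts at $2^{O(L)}$ or less, so there are $O(qKL)=O(qL^2)$ iterations.\qed

\subsection{The Proof of Lemma~\ref{lem:tight}}

We write $\ex$ for the excess in the tight network. We write $\ex_0$ for the excess that the same trees give in the weighted instance.

\paragraph{Proof of a.}
The excesses sum to zero, so surplus $0$ means that $\ex=0$. If $\ex_0(v)>0$, the arc $v\to o$ must then be present, so $y_v=\beta_v$. Likewise $\ex_0(v)<0$ implies $y_v=\alpha_v$. Thus $\rho_v(\ex_0(v))=y_v\ex_0(v)$ for all $v$. Both trees are minimum under $c_y$, so $P=g(y)$.

\paragraph{Proof of b.}
We may assume that $\Delta(y)>0$. By Theorem~\ref{thm:card}, some cut has $\lambda(Z)=\Delta(y)$, and no arc leaves this $Z$. Define $d$ on $N$ by $d=\one_Z$ if $o\notin Z$, and $d=\one_Z-\one$ if $o\in Z$. The absence of arcs out of $Z$ means that $y+d\in[\alpha,\beta]$.

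On each of the two graphs, $c_y$ is integral and $c_{y+d}-c_y$ takes values in a set of two consecutive integers. Sort the edges by $c_y$, breaking ties by $c_{y+d}$. This order is also nondecreasing in $c_{y+d}$. The greedy algorithm therefore finds trees that are minimum for both costs, and for these trees
\[
g(y+d)-g(y)=d\cdot\ex_0 .
\]
Together with $\varphi=0$, they form a configuration of the tight network in which $\ex(Z)=d\cdot\ex_0$. By \eqref{eq:cut}, this is at least $\lambda(Z)=\Delta(y)$.

\paragraph{Proof of c.}
Let $(T^+,T^-,\varphi)$ be the given configuration. Consider the directed graph on $N\cup\{o\}$ with the following arcs:
\begin{itemize}
\item for each exchange $(e,t)$ for $T^-$ in $H^-$, an arc $\pi(e)\to\pi(t)$ of length $c(e)-c(t)$;
\item for each exchange $(e,t)$ for $T^+$ in $H^+$, an arc $\pi(t)\to\pi(e)$ of length $c(e)-c(t)$;
\item for each $v\in N$, arcs $v\to o$ of length $\beta_v$ and $o\to v$ of length $-\alpha_v$;
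\item for each arc with $\varphi>0$, its reverse, with the opposite length.
\end{itemize}
Put $y_o=0$. The \emph{reduced length} of an arc is its length, plus the price of its head, minus the price of its tail. For an exchange this is $c_y(e)-c_y(t)$. All reduced lengths are nonnegative.

Let $D(v)$ be the distance to $v$, under reduced lengths, from the set of nodes with positive excess. It is finite because of the hub. To compute it, we replace the arcs of the first two kinds by $X(T^+,T^-)$ with the costs used in the previous proof. This preserves distances, because an exchange network has a path from $e$ to $t$ exactly when $(e,t)$ is an exchange. One direction is condition (i), and the other is Lemma~\ref{lem:X}c.

Set $y'=y-D+D(o)$. Reduced lengths under $y'$ are again nonnegative. Hence $y'\in[\alpha,\beta]$, the trees $T^\pm$ are minimum under $c_{y'}$, and the arcs with $\varphi>0$ still have reduced length zero. So $(T^+,T^-,\varphi)$ is a configuration of the tight network of $y'$, with surplus $\Delta(y)$. Some node has negative excess. A shortest path to it from a node of positive excess has reduced length zero under $y'$.

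Now take any cut $Z$ in the tight network of $y'$. We show that $\lambda(Z)<\Delta(y)$. If $Z$ omits a node of positive excess or contains a node of negative excess, then $\lambda(Z)\le\ex(Z)<\Delta(y)$. Otherwise some arc of our path leaves $Z$, and there are three cases.
\begin{itemize}
\item If it is of the third kind, it belongs to the tight network, and $\lambda(Z)<0$.
\item If it is of the fourth kind, then $\res(Z)>0$.
\item If it is an exchange, it turns one minimum spanning tree into another, and so it is an exchange in $H^\pm_{y'}$. The corresponding gap in \eqref{eq:cut} is then positive.
\end{itemize}
In the last two cases, \eqref{eq:cut} gives $\lambda(Z)<\ex(Z)\le\Delta(y)$. By Theorem~\ref{thm:card}, $\Delta(y')=\max_Z\lambda(Z)<\Delta(y)$.\qed

\section{Common Forests, Colorful Trees, and Arborescences}\label{sec:apps}

\begin{corollary}
Consider graphs with $m$ edges and integer weights of magnitude $m^{O(1)}$. We can compute the following deterministically, or report that none exists.
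\begin{enumerate}
\item In time $m^{1+o(1)}$, a largest or heaviest common forest of two graphs, or a lightest common spanning tree.
\item In time $m^{1+o(1)}$, a largest or heaviest forest of one graph whose removal leaves a second connected graph connected.
\item In time $m^{1+o(1)}$, a lightest spanning tree of an edge-colored graph that uses at most a given number of edges of each color.
\item In time $(km)^{1+o(1)}$, a lightest union of $k$ edge-disjoint spanning trees.
\item In time $(km)^{1+o(1)}$, a lightest set of arcs in a directed graph that is the union of $k$ arc-disjoint spanning arborescences with a given root.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $w$ be the weights. Below, $B$ is one more than the sum of the magnitudes of all costs in the instance.

\emph{1.} Glue the components of the two graphs to obtain $H^+$ and $H^-$. Take one node for each element, map both of its edges to it, and put $b=0$. The surplus is $|T^+\setminus T^-|$, so Theorem~\ref{thm:card} maximizes $|T^+\cap T^-|$. Every common forest lies in such an intersection.

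For the heaviest forest, delete the elements of negative weight. Take $c=-w$ on $E^+$, $c=0$ on $E^-$, $\alpha=0$ and $\beta=w$. Then $P=-w(T^+\cap T^-)$. For a common spanning tree, take $c=w$ on $E^+$, $c=0$ on $E^-$, and $\beta=-\alpha=B$.

\emph{2.} Glue both graphs into $H^+$, leave $H^-$ without edges, and take one node of supply $-1$ for each element. If $T_1$ and $T_2$ are the trees in the two graphs, the surplus is $|T_1\cap T_2|$. The sets that we seek are the subsets of the sets $T_1\setminus T_2$. For weights $w\ge0$, take $c=-w$ on the first graph, $c=0$ on the second, $\alpha=0$ and $\beta=w$. Then $P=-w(T_1\setminus T_2)$.

\emph{3.} Let $H^+$ be the graph, and map each edge to a node for its color. The supply of this node is minus the quota of the color. Take $c=w$, $\alpha=0$ and $\beta=B$.

\emph{4.} Glue $k$ copies of the graph, and apply part 3 with the copies of each edge forming a color of quota $1$.

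\emph{5.} By Edmonds' branching theorem \cite[Chapter 53]{Sch03}, the sets in question are those that are unions of $k$ disjoint spanning trees when directions are ignored, and that have in-degree $k$ at each vertex other than the root. Delete the arcs into the root, and glue $k$ copies of the underlying graph, with costs $w$, to form $H^+$. Map the copies of an arc $a$ to a node $a$. Give each non-root vertex a node of supply $-k$. Simulate a unit-capacity arc from the node $a$ to the node of the head of $a$, and take $\beta=-\alpha=B$.
\end{proof}

\appendix
\section{Computing Exchanges and Potentials}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
Store $T$ and $T'$ as dynamic trees \cite{ST83}. These support links, cuts, connectivity queries, and selection of the $i$th vertex on a path, each in amortized time $O(\log n)$.

Let $e=xx'$. The path from $x$ to $x'$ in $T'$ starts in one component of $T-e$ and ends in the other. A binary search along it, with $O(\log n)$ operations, finds an edge $f$ whose ends lie in different components. So $T-e+f$ is a spanning tree. Since $f\ne e$, we have $f\notin T$. Since $f$ lies on the cycle of $T'+e$, the set $T'+e-f$ is a spanning tree as well.
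\end{proof}

\paragraph{Distances and potentials.}
Suppose that a graph on $n$ nodes has no negative cycle and that every node is reachable from a source. Use Theorem~\ref{thm:flow} to send one unit from the source to each other node, with capacity $n$ on every arc. A shortest path tree shows that the optimal cost is the sum of the distances. Hence every arc that carries flow lies on a shortest path. These arcs reach every node, so a graph search along them gives all the distances.

To obtain optimal potentials for a minimum-cost flow, apply this to the residual graph of an optimal flow. Use a new source that is joined to every node by an arc of length zero. In our sign convention, the potentials are the negated distances.

If some arcs are uncapacitated and form no negative cycle, we may cap them at the sum of the finite capacities and the magnitudes of the supplies. This does not change the optimum. We then treat them as uncapacitated again in the residual graph.

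\end{document}
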